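\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\def\Ric{\operatorname{Ric}}
\def\Rm{\operatorname{Rm}}
\def\tr{\operatorname{tr}}
\def\dv{\operatorname{div}}
\def\n{\nabla}
\def\p{\partial}
\def\ve{\varepsilon}
\def\k{\kappa}
\def\l{\lambda}
\numberwithin{equation}{section}

\begin{document}

\title[Stability and Uniqueness of Steady Solitons]{Global Stability and Uniqueness of Positively Curved Steady Ricci Solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a positively curved steady gradient Ricci soliton of dimension $n\geq 3$ whose potential has a critical point attracts every positively curved Ricci flow that initially agrees with it outside a compact set. No smallness or symmetry is assumed. The proof rests on a uniqueness theorem: two such solitons are isometric if they are asymptotic to each other at an integrable rate. The results apply to the Bryant solitons and to the flying wings.
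\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stability of Steady Solitons}
A complete Riemannian manifold $(M^n,g)$ with a function $f$ satisfying
\begin{equation*}
\Ric=\n^2 f
\end{equation*}
is called a steady gradient Ricci soliton. It is a fixed point of the Ricci flow modulo diffeomorphisms. The first example was Hamilton's cigar \cite{Ha88}, and the first positively curved examples in higher dimensions were Bryant's rotationally symmetric solitons and Cao's K\"ahler solitons \cite{Cao}. Confirming a conjecture of Hamilton, Lai \cite{Lai24, Lai22} constructed the three-dimensional flying wings, which are collapsed and asymptotic to sectors. Many more examples were found by Lai \cite{Lai24}, by Chan, Conlon, and Lai \cite{CCL}, and by Chan, Lai, and Lee \cite{CLL}.

A basic question is whether these fixed points attract the flow. In dimension two, Wu \cite{Wu} and Hsu \cite{Hsu} proved convergence to the cigar for large classes of initial metrics. Chau and Schn\"urer \cite{CS} obtained the stability of Cao's solitons under the K\"ahler-Ricci flow. For the mean curvature flow, Clutterbuck, Schn\"urer, and Schulze \cite{CSS} showed that the bowl soliton is stable under arbitrarily large perturbations that decay at infinity. In all of these works the flow reduces to a scalar equation. For the Riemannian Ricci flow in dimensions $n\geq 3$, Deruelle \cite{De} proved that strictly linearly stable steady solitons are stable under perturbations that are small in $L^\infty$ and in $L^2(e^fdV)$, and he gave geometric conditions for linear stability. We know of no result for large perturbations without symmetry, and of no stability result for the flying wings.

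In this paper, we prove stability under large perturbations for the following class.

\begin{definition*}
A steady gradient Ricci soliton $(M^n,g,f)$ is \emph{admissible} if $n\geq 3$, the sectional curvature is nonnegative, $\Ric>0$, and $f$ has a critical point.
\end{definition*}

\begin{theorem}\label{thm global}
Let $(M^n,\bar g,\bar f)$ be an admissible soliton. Let $g_0$ be a metric on $M$ with positive sectional curvature that agrees with $\bar g$ outside a compact set, and let $g(t)$, $t\in[0,T)$, be the maximal Ricci flow of bounded curvature with $g(0)=g_0$. Suppose that $g(t)$ has nonnegative sectional curvature. Then $T=\infty$, and there are diffeomorphisms $\psi_t$ of $M$ and constants $\delta>0$, $C_k$ such that
\begin{equation*}
\|\psi_t^*g(t)-\bar g\|_{C^k(M,\bar g)}\leq C_ke^{-\delta t}
\end{equation*}
for all $t\geq 0$ and $k\geq 0$.
\end{theorem}

\begin{remark}
The assumption on $g(t)$ holds automatically if $g_0$ has nonnegative complex sectional curvature \cite{BS}, and in particular if $n=3$ or $g_0$ has nonnegative curvature operator.
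\end{remark}

\begin{remark}
Nothing is assumed about the asymptotic geometry of $\bar g$. The soliton may be collapsed, and its curvature need not decay. The Bryant solitons, Cao's solitons on $\mathbb{C}^m$ with $m\geq 2$, and the positively curved flying wings of \cite{Lai24, Lai22, CLL} are all admissible.
\end{remark}

Lai \cite[Theorem 1.4]{Lai25} proved that the potential of a three-dimensional steady gradient soliton with positive curvature always has a critical point. This gives

\begin{corollary}
Let $(M^3,\bar g)$ be any steady gradient Ricci soliton with positive sectional curvature. The Ricci flow of every positively curved metric that agrees with $\bar g$ outside a compact set exists for all time and converges to $\bar g$ exponentially fast, modulo diffeomorphisms.
\end{corollary}

A large perturbation of arbitrary curvature may contain a neck that pinches, so Theorem \ref{thm global} needs some curvature assumption. For small perturbations none is needed, and any exponential rate of decay is enough.

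\begin{theorem}\label{thm local}
Let $(M^n,\bar g,f)$ be an admissible soliton with critical point $p$. For every $\delta>0$ there is $\ve>0$ with the following property. If $g_0$ is a smooth metric with $|g_0-\bar g|_{\bar g}\leq \ve e^{-\delta d(p,\cdot)}$, then the Ricci-DeTurck flow \eqref{eq DeTurck} starting from $g_0$ exists for all time and converges to $\bar g$ exponentially fast in every $C^k$.
\end{theorem}

\subsection{Uniqueness from the Geometry at Infinity}
Stability under large perturbations cannot hold if two different solitons look alike at infinity. Brendle \cite{Br13, Br14} proved that the Bryant soliton is the only positively curved steady soliton that is asymptotically cylindrical. Lai \cite{Lai25} showed that in dimension three it is the only one asymptotic to a ray, and that every flying wing is $O(2)$-symmetric. For recent uniqueness results, see Chan and Lai \cite{CL} and Fang \cite{Fang}. These theorems concern specific asymptotic models. We prove one that needs no model.

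\begin{theorem}\label{thm unique}
Let $(M_i^n,g_i,f_i)$, $i=1,2$, be admissible solitons with critical points $p_i$. Suppose that there is a diffeomorphism $\Psi$ from the complement of a compact set in $M_1$ onto the complement of a compact set in $M_2$ such that
\begin{enumerate}
\item $|\Psi^*g_2-g_1|_{g_1}\leq \omega(d(p_1,\cdot))$ for a nonincreasing function $\omega$ with $\int_0^\infty \omega<\infty$;
\item at infinity, $f_2\circ\Psi-f_1$ tends to a constant and its differential tends to zero.
\end{enumerate}
Then $(M_1,g_1)$ and $(M_2,g_2)$ are isometric.
\end{theorem}

Our starting point is the mechanism behind the matrix Li-Yau-Hamilton estimates of Li and Zhang \cite{LZ}. When the heat equation is coupled with the Ricci flow, the Hessian of a solution satisfies the Lichnerowicz heat equation with no terms in $\n\Ric$. In the equation for an extreme eigenvalue the Ricci terms cancel, and what remains has a sign if the sectional curvature is nonnegative. We use this in two ways.

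First, if $u$ solves the heat equation, then $\Ric-\n^2u$ measures how far the flow is from a steady soliton, and it solves a linear, order-preserving equation however large it is. We show that it decays exponentially, so that the flow converges to some steady soliton. The preservation of convexity along the Ricci flow goes back to Ni \cite{Ni}, and Chan, Lee, and Peachey \cite{CLP} used a similar tensor to recognize expanding solitons.

Second, the same eigenvalue computation shows that the harmonic map heat flow into a nonnegatively curved Ricci flow preserves distance non-increasing maps. This is due to Bamler and Brendle \cite{BB}, and Flower, Lee, and Schulze \cite{FLS} recently combined it with heat flows of convex functions to prove the uniqueness of Ricci flows from singular data. To apply it to steady solitons, we construct super Ricci flows that absorb an arbitrarily large localized error and then relax to the soliton. The use of the Ricci tensor as a barrier for the Lichnerowicz Laplacian appears in \cite{Br13, Br14} and, through the estimate of Anderson and Chow, in \cite{Lai25}.

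\textbf{Note:} All maximum principles below are applied to bounded functions or tensors on complete manifolds of bounded geometry. We write $R_{ijij}$ for the sectional curvatures, and $C$ for constants that may change from line to line.

Section 2 contains the evolution equations and the comparison principle. The barriers are constructed in Section 3 and used in Section 4 to prove Theorem \ref{thm unique}. Theorems \ref{thm global} and \ref{thm local} are proved in Sections 5 and 6.

\section{Evolution Equations}

For a family of metrics $g(t)$ and vector fields $X(t)$, set
\begin{equation*}
\E(g,X):=\p_tg+2\Ric-\LL_Xg,\qquad \Box:=\p_t-\Delta-\n_X .
\end{equation*}
We call $(g,X)$ a \emph{Ricci flow with drift} if $\E=0$, and a \emph{super Ricci flow} if $\E\geq 0$. A steady soliton is a stationary Ricci flow with drift $X=\n f$. We say that $(g,X)$ has \emph{bounded geometry} if, on each compact time interval, the metrics are complete, the injectivity radius is bounded below, and $\Rm$, $\p_tg$, $X$ and all their derivatives are bounded. The Lichnerowicz Laplacian is
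\begin{equation*}
\Delta_LS_{ij}=\Delta S_{ij}+2R_{ikjl}S_{kl}-R_{ik}S_{jk}-R_{jk}S_{ik}.
\end{equation*}

Let $e$ be a unit eigenvector of a symmetric two-tensor $S$ at some point, with eigenvalue $\l$. Extend $e$ by parallel transport along radial geodesics and keep it fixed in time. At that point,
\begin{equation}\label{eq eigen}
\Box\,\frac{S(e,e)}{g(e,e)}=\big[(\p_t-\Delta-\LL_X)S\big](e,e)+2\l\Ric(e,e)-\l\,\E(g,X)(e,e).
\end{equation}
If $\l$ is the smallest or the largest eigenvalue, this quotient is a barrier for it.

\begin{lemma}[cf. {\cite[Sections 2 and 3]{LZ}}]\label{lem Lich}
(a) Under the Ricci flow, $\Ric$ solves $\p_tS=\Delta_LS$, and so does $\n^2u$ whenever $\p_tu=\Delta u$.

(b) Let $(g,X)$ be a Ricci flow with drift that has bounded geometry and nonnegative sectional curvature. Let $S$ be bounded and satisfy $(\p_t-\Delta_L-\LL_X)S\geq 0$. Then the conditions $S\geq 0$ and $S>0$ are preserved.
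\end{lemma}

\begin{proof}
Part (a) is the evolution equation of the Ricci tensor together with \cite[Lemma 2.1]{LZ}. For (b), let $\l_1\leq\dots\leq\l_n$ be the eigenvalues of $S$. The Ricci terms in \eqref{eq eigen} cancel, and
$\Box\l_1\geq 2\sum_kR_{1k1k}\l_k\geq 2R_{11}\l_1$
in the barrier sense. Now apply the weak and strong maximum principles.
\end{proof}

The restriction $n\geq 3$ enters through the tensor
\begin{equation*}
G:=Rg-2\Ric .
\end{equation*}
In an orthonormal frame, $G_{11}=2\sum_{2\leq i<j}R_{ijij}$, so $G\geq 0$ if the sectional curvature is nonnegative.

\begin{lemma}\label{lem G}
On a Ricci flow of dimension $n\geq 3$ with nonnegative sectional curvature and $\Ric>0$, we have $G>0$ after the initial time.
\end{lemma}

\begin{proof}
Suppose that $G_{11}=0$ at some point, in a frame that diagonalizes $\Ric$. Then $R_{kk}=R_{1k1k}$ for $k\geq 2$, and $R_{11}=\sum_{k\geq2}R_{kk}$. By \eqref{eq eigen} and $(\p_t-\Delta)R=2|\Ric|^2$, the nonnegative function $G(e_1,e_1)/g(e_1,e_1)$ has heat operator
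\begin{equation*}
2|\Ric|^2-4\sum_{k\geq 2}R_{1k1k}R_{kk}=4\sum_{2\leq k<l}R_{kk}R_{ll}>0
\end{equation*}
at a point where it vanishes. This is impossible.
\end{proof}

The next result is the comparison principle of \cite{BB}, in the form that we need.

\begin{proposition}\label{prop comparison}
Let $(M_1^n,g_1,X_1)$ be a super Ricci flow and $(M_2^n,g_2,X_2)$ a Ricci flow with drift, both defined for $t\geq 0$ and of bounded geometry. Suppose that $g_2$ has nonnegative sectional curvature. If $F_0:M_1\to M_2$ is smooth and $F_0^*g_2(0)\leq g_1(0)$, then the equation
\begin{equation}\label{eq HMHF}
\p_tF=\Delta_{g_1,g_2}F+dF(X_1)-X_2\circ F,\qquad F(\cdot,0)=F_0,
\end{equation}
has a solution for all $t\geq 0$ with $F^*g_2\leq g_1$. On compact time intervals, $F_t$ stays at a bounded distance from $F_0$.

Moreover, let $v(\cdot,t)$ be convex functions on $M_2$ with $\Box_2v=-\Lambda$ for a constant $\Lambda$. Then
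\begin{equation}\label{eq potential}
\Box_1(v\circ F)=-\Lambda+\sum_k(1-\l_k)\n^2v(E_k,E_k)\geq -\Lambda,
\end{equation}
where $dF(e_k)=\sqrt{\l_k}\,E_k$ for suitable orthonormal frames $\{e_k\}$ and $\{E_k\}$.
\end{proposition}

\begin{proof}
Write $S=F^*g_2$ and $F_i=dF(e_i)$. The Bochner formula and the equation $\E(g_2,X_2)=0$ give
\begin{eqnarray*}
(\p_t-\Delta-\LL_{X_1})S_{ij}&=&-2\langle\n_kF_i,\n_kF_j\rangle-R_{ik}S_{jk}-R_{jk}S_{ik}\\
&&+2\Rm_2(F_i,F_k,F_j,F_k)-2\Ric_2(F_i,F_j).
\end{eqnarray*}
Let $\l=\l_1$ be the largest eigenvalue of $S$, and let $K_k\geq 0$ be the sectional curvature of $E_1\wedge E_k$. The Ricci terms of $g_1$ cancel in \eqref{eq eigen}, and we get
\begin{equation}\label{eq lambda}
\Box_1\l\leq 2\l\sum_{k\geq2}K_k(\l_k-1)\leq 2\l(\l-1)\Ric_2(E_1,E_1)
\end{equation}
in the barrier sense.

Equation \eqref{eq HMHF} is a semilinear parabolic system. If the initial map has bounded derivatives of all orders, the usual fixed point argument in exponential coordinates gives a solution for a short time. By interior estimates, it continues as long as $|dF|$ is bounded, and $|\p_tF|\leq C(1+t^{-1/2})$. Now mollify $F_0$ at scales tending to zero. This gives such initial maps with $\l\leq 1+o(1)$. By \eqref{eq lambda}, the corresponding solutions exist on intervals exhausting $[0,\infty)$, and they subconverge to a solution with $\l\leq 1$.

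Finally, \eqref{eq potential} follows from the chain rule
$\Box_1(v\circ F)=(\p_tv-X_2v)\circ F-\tr F^*\n^2v$.
\end{proof}

If $F_0$ is proper and has nonzero degree, then so does $F_t$. In particular, $F_t$ is surjective.

\section{Barriers on a Steady Soliton}

In this section, $(M^n,g,f)$ is an admissible soliton with critical point $p$, and $f(p)=0$. We write $d=d(p,\cdot)$, $\Lambda=R(p)$, $\Delta_f=\Delta+\n_{\n f}$, $\Box=\p_t-\Delta_f$, and
\begin{equation*}
LS:=\Delta_LS+\LL_{\n f}S,\qquad\text{that is,}\qquad LS_{ij}=\Delta_fS_{ij}+2R_{ikjl}S_{kl}.
\end{equation*}
The standard identities $R+|\n f|^2=\Lambda$ and $\n R=-2\Ric(\n f)$ hold, as do
\begin{equation}\label{eq identities}
\Delta_ff=\Lambda,\quad \Delta_fe^{-f}=-Re^{-f},\quad \Delta_fR=-2|\Ric|^2,\quad L\Ric=0,\quad Lg=2\Ric .
\end{equation}
Since $f$ is strictly convex, $M$ is diffeomorphic to $\R^n$, and there is $a>0$ with $\langle\n f,\n d\rangle\geq a$ almost everywhere on $\{d\geq 1\}$. Thus $f+1$ is comparable to $d+1$. By Lemma \ref{lem G}, $G>0$.

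We will use the following fact several times. A complete manifold with sectional curvature at most $K$ and with a strictly convex exhaustion function has injectivity radius at least $\pi/\sqrt K$. Otherwise, minimizing the injectivity radius over a sublevel set and applying Klingenberg's lemma would produce a closed geodesic.

As $|\Rm|\leq CR\leq C\Lambda$, this fact and Shi's estimates show that the soliton has bounded geometry. Since $|\n\log R|\leq C$, elliptic estimates for the system $\Delta_f\Rm=\Rm*\Rm$ give
\begin{equation}\label{eq derivatives}
|\n^k\Rm|\leq C_kR .
\end{equation}

\subsection{Two auxiliary functions}

\begin{lemma}\label{lem r}
There are $\sigma>0$ and a smooth function $r\geq 0$ such that $|r-d|\leq C$, $|\n^kr|\leq C_k$ for $k\geq 1$, and $\Delta_fr\geq 3\sigma$ on $M$, and such that $\n^2r$, $\n^3r$ and $\n_{\n r}\Ric$ tend to zero at infinity.
\end{lemma}

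\begin{proof}
Let $r_0(x)=\int_{T_xM}d(\exp_x\xi)\rho(|\xi|)\,d\xi$, where $\rho$ is a fixed mollifier whose support is smaller than the injectivity radius. Then $r_0-d$ and the derivatives of $r_0$ are bounded.

Let $x_i\to\infty$. Along a subsequence, $(M,g,f-f(x_i),x_i)$ converges smoothly, and $d-d(x_i)$ converges to a function $\ell$. We claim that $\ell$ is affine. Since the asymptotic cone of $M$ is a metric cone, there are points $y_i$ with $d(y_i)=2d(x_i)$ and $d(x_i,y_i)=(1+o(1))d(x_i)$. By Toponogov's theorem, $\n d+\n d(y_i,\cdot)$ tends to zero on balls of fixed radius about $x_i$. So $d(y_i,\cdot)-d(y_i,x_i)$ converges to $-\ell$. Both $\ell$ and $-\ell$ are concave by Hessian comparison, which proves the claim.

Mollification does not change an affine function, so $r_0-d(x_i)$ converges smoothly to $\ell$. The field $\n\ell$ is parallel, and its inner product with the limit of $\n f$ is at least $a$. Hence $\n^2r_0$, $\n^3r_0$ and $\n_{\n r_0}\Ric$ tend to zero at infinity, and $\liminf\Delta_fr_0\geq a$. Since $\Delta_f(1-e^{-f})>0$, the function $r=r_0+C(1-e^{-f})$ with $C$ large has the required properties, with $\sigma=a/6$.
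\end{proof}

We know no rate for the decay of $\n_{\n r}\Ric$. To absorb this term, we introduce
\begin{equation*}
\Sigma:=R^{-7/4}|\n\Ric|^2+R^{5/4}.
\end{equation*}

\begin{lemma}\label{lem chi}
(a) $|\n_{\n r}\Ric|/\Sigma$ tends to zero at infinity.

(b) There are $\k_0>0$ and a smooth function $0\leq\chi\leq 1$ with
\begin{equation*}
-\Delta_f\chi\geq\k_0\Sigma,\qquad 4|\n r||\n\chi|\leq\sigma,\qquad |\n^k\chi|\leq C_kR^{1/4}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\eta>0$. Since $\Sigma\geq 2R^{-1/4}|\n\Ric|$, the ratio in (a) is at most $C\eta^{1/4}$ on $\{R\leq\eta\}$. On $\{R\geq\eta\}$ we have $\Sigma\geq\eta^{5/4}$, and Lemma \ref{lem r} applies. This proves (a).

From \eqref{eq identities} and $R^2/n\leq|\Ric|^2\leq R^2$, we compute
\begin{eqnarray*}
-\Delta_fR^{1/4}&\geq& C^{-1}R^{-7/4}\left(R^3+|\n R|^2\right),\\
\Delta_f\big(R^{-7/4}|\Ric|^2\big)&\geq& R^{-7/4}\left(2|\n\Ric|^2-C|\n R||\n\Ric|-C|\n R|^2-CR^3\right)\\
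&\geq& R^{-7/4}\left(|\n\Ric|^2-C|\n R|^2-CR^3\right).
\end{eqnarray*}
So for $C_0$ large, $\chi_0=C_0R^{1/4}-R^{-7/4}|\Ric|^2$ is nonnegative and satisfies $-\Delta_f\chi_0\geq\Sigma$. In view of \eqref{eq derivatives}, we can take $\chi=\k_0\chi_0$ with $\k_0$ small.
\end{proof}

\subsection{The linear barrier}
For $\delta>0$ and $t\geq 0$, define
\begin{equation}\label{eq def S}
c=e^{-\delta(r+\sigma t)},\quad \mu=\delta c,\quad w=\tfrac{\sigma}{2}\mu(1+\chi)+B\delta e^{-\delta\sigma t-f},\quad S=2c\Ric+wg .
\end{equation}
It is essential that the constants in the next lemma do not depend on $\delta$.

\begin{lemma}\label{lem linear}
There are positive constants $B$, $\k$, $C$ and $\delta_0\leq 1$ such that for all $0<\delta\leq\delta_0$,
\begin{equation}\label{eq linear}
\Box c\geq\sigma\mu,\qquad \tfrac{\sigma}{2}\mu\leq w\leq C\mu,\qquad (\p_t-L)S\geq\k\mu(\delta+\Sigma)g .
\end{equation}
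\end{lemma}

\begin{proof}
Choose $\delta_0$ with $\delta_0|\n r|^2\leq\sigma$ and $\delta_0r\leq f/2+1$. Then
\begin{equation*}
\Box c=\mu\left(\Delta_fr-\sigma-\delta|\n r|^2\right)\geq\sigma\mu .
\end{equation*}
Write $w=w_1+w_2$ for the two terms in \eqref{eq def S}. We have
\begin{equation}\label{eq w2}
w_1\leq\sigma\mu,\qquad B\mu e^{-f}\leq w_2\leq B\mu e^{1-f/2}.
\end{equation}
By Lemma \ref{lem chi}(b),
\begin{equation*}
\Box\big(\mu(1+\chi)\big)=(1+\chi)\Box\mu-\mu\Delta_f\chi+2\delta\mu\langle\n r,\n\chi\rangle\geq\tfrac{\sigma}{2}\delta\mu+\k_0\mu\Sigma .
\end{equation*}
Hence $\Box w_1\geq 2\k\mu(\delta+\Sigma)$ for some $\k>0$. The identities \eqref{eq identities} give
\begin{equation*}
(\p_t-L)S=2(\Box c-w_1)\Ric+(\Box w_1)g+4\mu\n_{\n r}\Ric+w_2(G-\delta\sigma g).
\end{equation*}
The first term on the right is nonnegative.

By Lemma \ref{lem chi}(a), $4|\n_{\n r}\Ric|\leq\k\Sigma$ outside a compact set. Since $G>0$, we can fix $B$ so that $\frac12Be^{-f}G\geq 4|\n_{\n r}\Ric|g$ on that set. Then
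\begin{equation*}
4\mu\n_{\n r}\Ric+\tfrac12w_2G\geq-\k\mu\Sigma g\quad\text{on }M.
\end{equation*}
By \eqref{eq w2}, $\sigma w_2\leq\k\mu$ outside a second compact set. We decrease $\delta_0$ so that $G\geq 2\delta_0\sigma g$ on that set. Then
\begin{equation*}
w_2\left(\tfrac12G-\delta\sigma g\right)\geq-\k\mu\delta g\quad\text{on }M.
\end{equation*}
Adding these estimates proves \eqref{eq linear}.
\end{proof}

\subsection{The nonlinear barrier}
By a \emph{profile} we mean a function
\begin{equation*}
c=\sum_ja_je^{-\delta_j(r+\sigma t)},\qquad a_j\geq 0,\quad 0<\delta_j\leq\delta_0,\quad \|c\|:=\sum_ja_j<\infty .
\end{equation*}
We define $\mu$, $w$ and $S$ from \eqref{eq def S} by linearity, and we set $\nu=\sum_ja_j\delta_j^2e^{-\delta_j(r+\sigma t)}$. The first two inequalities in \eqref{eq linear} still hold, and
\begin{equation}\label{eq profile}
(\p_t-L)S\geq\k(\nu+\mu\Sigma)g,\qquad \nu\leq\mu,\qquad \mu^2\leq\|c\|\,\nu .
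\end{equation}
The last bound is the Cauchy-Schwarz inequality.

We need profiles for which $c$ is large, so $S$ is not a small perturbation of $g$. Its large part is infinitesimally a diffeomorphism, however, and we subtract it. Define
\begin{eqnarray*}
H&:=&S-\LL_{c\n f}\,g\;=\;wg-dc\otimes df-df\otimes dc,\\
Y&:=&2\Ric(\n c)-R\n c+\left(1-\tfrac n2\right)\n w-\left(\p_tc-\langle\n f,\n c\rangle\right)\n f .
\end{eqnarray*}
Only derivatives of $c$ appear in $H$ and $Y$.

\begin{proposition}\label{prop barrier}
For every sufficiently small $\eta>0$, the following holds. Let $c_1$ be a profile with $\|c_1\|\leq\eta$, let $A>0$, and let
\begin{equation*}
c=c_1+Ae^{-\delta(r+\sigma t)} .
\end{equation*}
If $\delta$ is small enough, depending on $\eta$ and $A$, then $\mu\leq 2\eta$ and $(g+H,\n f+Y)$ is a super Ricci flow of bounded geometry. Moreover, $|H|+|\n H|+|Y|\leq C\mu$, where $C$ depends only on the soliton.
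\end{proposition}

\begin{proof}
Let $\beta(S)=\dv S-\frac12\n\tr S$. The linearization of $2\Ric$ in the direction $S$ is $-\Delta_LS+\LL_{\beta(S)}g$. So the linearization of $\E$ at $(g,\n f)$ is
\begin{equation*}
\E'(S,Z)=(\p_t-L)S+\LL_{\beta(S)-Z}\,g .
\end{equation*}
By diffeomorphism invariance, $\E'(\LL_\xi g,\p_t\xi+[\xi,\n f])=0$ for every time-dependent vector field $\xi$. For $\xi=c\n f$, the contracted Bianchi identity gives
$Y=\beta(S)-\p_t\xi-[\xi,\n f]$.
Therefore
\begin{equation}\label{eq linearization}
\E'(H,Y)=(\p_t-L)S .
\end{equation}

Consider the bounded function $b=R^{1/4}+|\n^2r|+|\n^3r|+e^{-f/2}$. From \eqref{eq derivatives}, \eqref{eq w2} and Lemma \ref{lem chi}, we obtain
\begin{equation*}
|H|+|Y|\leq C\mu,\qquad |\n H|+|\n^2H|+|\n Y|\leq C(\nu+\mu b).
\end{equation*}
All higher derivatives are bounded by multiples of $\mu$ as well. We require $A\delta\leq\eta$, so that $\mu\leq 2\eta$ and $|H|\leq\frac12$. Then
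\begin{eqnarray*}
|\E(g+H,\n f+Y)-\E'(H,Y)|&\leq& C\left(|H||\n^2H|+|\n H|^2+|Y||\n H|+|H||\n Y|\right)\\
&\leq& C\mu(\nu+\mu b).
\end{eqnarray*}
By \eqref{eq profile} and \eqref{eq linearization}, it suffices to prove
\begin{equation}\label{eq absorb}
\mu\nu+\mu^2b\leq C\eta(\nu+\mu\Sigma)
\end{equation}
with $C$ independent of $\eta$ and $A$.

Clearly $\mu\nu\leq 2\eta\nu$. Write $\mu=\mu_1+\mu_2$ according to the two terms of $c$. By \eqref{eq profile},
\begin{equation*}
\mu_1^2\leq\eta\nu,\qquad \mu_2^2\leq A\nu .
\end{equation*}
So \eqref{eq absorb} holds on $\{b\leq\eta/A\}$. The last three terms of $b$ tend to zero at infinity, and $R>0$. Hence on $\{b\geq\eta/A\}$ the function $R$, and with it $\Sigma$, has a positive lower bound that depends on $\eta/A$ but not on $\delta$. On this set, $\mu_2^2b\leq CA\delta\mu\leq\eta\mu\Sigma$ once $\delta$ is small. This proves \eqref{eq absorb}.
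\end{proof}

\section{Uniqueness of Steady Solitons}

\begin{proof}[Proof of Theorem \ref{thm unique}]
Normalize $f_i(p_i)=0$, and let $\Lambda_i=R(p_i)$ and $m=\lim(f_2\circ\Psi-f_1)$. The functions $1+d(p_2,\Psi(\cdot))$ and $1+d(p_1,\cdot)$ are comparable near infinity, so $\Psi^{-1}$ satisfies hypotheses of the same form, with $-m$ in place of $m$. Exchanging the solitons if necessary, we may assume that
\begin{equation}\label{eq order}
\text{either}\quad\Lambda_1>\Lambda_2,\qquad\text{or}\quad\Lambda_1=\Lambda_2\ \text{ and }\ m\geq 0 .
\end{equation}
After shrinking its domain, we extend $\Psi$ to a smooth proper map $M_1\to M_2\cong\R^n$ of degree $\pm1$. The constructions of Section 3 will be applied on $M_1$. Since $r-d$ is bounded, we may replace $\omega$ by a translate and assume that $\Psi^*g_2\leq(1+\omega(r))g_1$ for $r$ large.

\medskip
{\it Step 1.} We construct a profile $c$ and a map $F_0$ with $F_0^*g_2\leq g_1+H$ at $t=0$.

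Fix a small $\eta$, and let
\begin{equation*}
c_1=\frac{6e^2}{\sigma}\sum_{j\geq j_0}2^j\omega(2^j)\,e^{-2^{-j}(r+\sigma t)} .
\end{equation*}
As $\omega$ is nonincreasing and integrable, $c_1$ is a profile with $\|c_1\|\leq\eta$ when $j_0$ is large. At $t=0$ and for $r\geq 2^{j_0}$, it satisfies $\frac{\sigma}{6}\mu_1\geq\omega(r)$. Let $c=c_1+Ae^{-\delta(r+\sigma t)}$ as in Proposition \ref{prop barrier}.

Denote by $\Theta_s$ the flow of $-\n f_2$. Since $f_2$ is strictly convex, $\Theta_s^*g_2\leq g_2$ for $s\geq0$. As $s\to\infty$, both $|d\Theta_s|$ and $|\n f_2|\circ\Theta_s$ tend to zero uniformly on compact sets. Define
\begin{equation*}
F_0(x)=\Theta_{c(x,0)}(\Psi(x)).
\end{equation*}
Its differential is
\begin{equation}\label{eq dF0}
dF_0(V)=d\Theta_c\big(d\Psi(V)-dc(V)\n f_2\big).
\end{equation}
Since $|dc|\leq C\mu$, we get
\begin{eqnarray*}
F_0^*g_2&\leq&\Psi^*g_2-dc\otimes d(f_2\circ\Psi)-d(f_2\circ\Psi)\otimes dc+\Lambda_2\,dc\otimes dc\\
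&\leq& g_1-dc\otimes df_1-df_1\otimes dc+\left(\omega(r)+C\mu|d(f_2\circ\Psi-f_1)|+C\mu^2\right)g_1
\end{eqnarray*}
for $r$ large. If $\eta$ is small, there is $r_1$, independent of $A$ and $\delta$, such that each of the three terms in the last parenthesis is at most $\frac{\sigma}{6}\mu$ on $\{r\geq r_1\}$. As $w\geq\frac{\sigma}{2}\mu$, we have $F_0^*g_2\leq g_1+H$ there.

On $\{r\leq r_1\}$ we have $c\geq A/2$, provided that $\delta r_1\leq\frac12$. By \eqref{eq dF0}, we can fix $A$ so large that $F_0^*g_2\leq\frac12g_1\leq g_1+H$ on this set. Finally, we fix $\delta$ so small that Proposition \ref{prop barrier} applies.

\medskip
{\it Step 2.} We deform $F_0$ and compare the potentials.

Apply Proposition \ref{prop comparison} with domain $(g_1+H,\n f_1+Y)$ and target $(g_2,\n f_2)$. We obtain surjective maps $F_t$ with $F_t^*g_2\leq g_1+H$ for all $t\geq 0$. Let $\widetilde\Box$ be the heat operator of the domain. Since $|H|+|\n H|+|Y|\leq C\mu$ and $\mu\leq 2\eta$,
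\begin{equation*}
\widetilde\Box f_1\leq-\Lambda_1+C\mu,\qquad \widetilde\Box c\geq\sigma\mu-C\mu^2\geq\tfrac{\sigma}{2}\mu .
\end{equation*}
The function $\Omega=f_2\circ F-f_1-m$ is bounded on compact time intervals. By \eqref{eq potential} with $v=f_2$, it satisfies
\begin{equation*}
\widetilde\Box\Omega\geq\Lambda_1-\Lambda_2-C\mu .
\end{equation*}
At $t=0$, we have $f_2\circ F_0\geq f_2\circ\Psi-\Lambda_2c$. So for every $\ve>0$ there is $C_\ve$ with $\Omega\geq-\ve-C_\ve c$ at $t=0$. After increasing $C_\ve$, the maximum principle gives
\begin{equation*}
\Omega\geq(\Lambda_1-\Lambda_2)t-\ve-C_\ve c\qquad\text{for all }t\geq 0 .
\end{equation*}
Since $\sup c\to 0$ as $t\to\infty$, we conclude that
\begin{equation}\label{eq Omega}
\inf_{M_1}\Omega(\cdot,t)\geq(\Lambda_1-\Lambda_2)t-o(1).
\end{equation}

\medskip
{\it Step 3.} We pass to the limit.

Choose $x_t$ with $F_t(x_t)=p_2$. By \eqref{eq Omega},
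\begin{equation*}
f_1(x_t)+m+(\Lambda_1-\Lambda_2)t\leq o(1).
\end{equation*}
In view of \eqref{eq order}, this forces $\Lambda_1=\Lambda_2$, $m=0$, and $x_t\to p_1$.

As $t\to\infty$, $H$ and $Y$ tend to zero with all their derivatives. By interior estimates, there are $t_j\to\infty$ such that $F(\cdot,t_j+t)$ converges locally smoothly to a solution $F^\infty$ of \eqref{eq HMHF} between the two solitons, defined for all $t\in\R$. It satisfies $(F^\infty)^*g_2\leq g_1$. The function $\Omega^\infty=f_2\circ F^\infty-f_1$ is nonnegative and vanishes at $(p_1,0)$, and by \eqref{eq potential},
\begin{equation*}
\Box\Omega^\infty=\sum_k(1-\l_k)\Ric_2(E_k,E_k)\geq 0 .
\end{equation*}
The strong maximum principle implies that $\Omega^\infty\equiv 0$ for $t\leq 0$. Since $\Ric_2>0$, all the $\l_k$ equal one. Thus $F^\infty(\cdot,0)$ is a local isometry between complete simply connected manifolds, and so it is an isometry.
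\end{proof}

\section{Stability under Large Perturbations}

\begin{proof}[Proof of Theorem \ref{thm global}]
Let $\bar p$ be the critical point of $\bar f$. Normalize $\bar f(\bar p)=0$, and let $\Lambda$ be the scalar curvature of $\bar g$ at $\bar p$. We will show that the flow converges to an admissible soliton that is exponentially asymptotic to $\bar g$, and then apply Theorem \ref{thm unique}.

\medskip
{\it Step 1.} We construct a potential and bound the curvature.

Choose $s$ with $g_0=\bar g$ on $\{\bar f\geq s\}$. By Greene and Wu \cite{GW}, a complete noncompact manifold of positive sectional curvature has a smooth strictly convex function. Let $\varphi$ be such a function for $g_0$, scaled so that $|\varphi|<1$ on $\{\bar f\leq s+4\}$. Let $f_0$ be a regularized maximum of $\bar f$ and $s+2+\varphi$ on this set, and let $f_0=\bar f$ elsewhere. Then $f_0$ is strictly convex for $g_0$, and $\n^2f_0=\Ric_{g_0}$ outside a compact set.

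Let $u$ be the solution of $\p_tu=\Delta_{g(t)}u$, $u(\cdot,0)=f_0$, for which $u-f_0$ is bounded on compact time intervals. For some $A\geq 1$, the inequalities
\begin{equation}\label{eq two sided}
0<A^{-1}\Ric\leq\n^2u\leq A\Ric
\end{equation}
hold at $t=0$. By Lemma \ref{lem Lich}, they hold for all $t$. Therefore
\begin{equation*}
(\p_t-\Delta)\left(R+A^2|\n u|^2\right)=2|\Ric|^2-2A^2|\n^2u|^2\leq 0 .
\end{equation*}
So $R$ and $|\n u|$ are bounded independently of $t$, and $T=\infty$. Since $u$ is a strictly convex exhaustion function, the injectivity radius has a uniform lower bound. All derivatives of $\Rm$ and of $\n u$ are uniformly bounded as well.

\medskip
{\it Step 2.} Let $v=u-\Lambda t$, and let $p_t$ be the minimum point of $v(\cdot,t)$. We claim that
\begin{equation}\label{eq proper}
|v(p_t,t)|\leq C,\qquad v(\cdot,t)\geq a\,d_t(p_t,\cdot)-C
\end{equation}
for some $a>0$ and all $t\geq 0$.

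The flow of $-\n f_0$ does not increase lengths with respect to $g_0$, and its differential tends to zero uniformly on compact sets. So at a large fixed time it gives a distance non-increasing map $F_0:(M,\bar g)\to(M,g_0)$. In the same way, the flow of $-\n\bar f$ gives a distance non-increasing map $F_0':(M,g_0)\to(M,\bar g)$. Both maps are at a bounded distance from the identity.

We apply Proposition \ref{prop comparison} to $(\bar g,\n\bar f)$ and $(g(t),0)$, in both directions. The functions $\bar f$ and $v$ are convex, and each of them solves $\Box(\cdot)=-\Lambda$ on its own flow. By \eqref{eq potential} and the maximum principle, we obtain surjective, distance non-increasing maps $F_t$ and $F_t'$ with
\begin{equation*}
v\circ F_t\geq\bar f-C,\qquad \bar f\circ F'_t\geq v-C .
\end{equation*}
Evaluating the second inequality at a preimage of $\bar p$ gives $v(p_t,t)\leq C$. Every point $y$ is of the form $F_t(x)$, so the first inequality gives
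\begin{equation*}
v(y,t)\geq\bar f(x)-C\geq a\,d_{\bar g}(\bar p,x)-C\geq a\,d_t(F_t(\bar p),y)-C .
\end{equation*}
Taking $y=p_t$ shows that $d_t(F_t(\bar p),p_t)\leq C$, and \eqref{eq proper} follows.

\medskip
{\it Step 3.} We claim that for every $D$ there is $\k_D>0$ such that
\begin{equation}\label{eq tip}
\Ric\geq\k_Dg\quad\text{and}\quad G\geq\k_Dg\qquad\text{on }B_t(p_t,D),\ \text{for all }t\geq 0 .
\end{equation}

On bounded time intervals this follows from \eqref{eq two sided}, Lemma \ref{lem G}, and the positivity of the curvature of $g_0$. Suppose that it fails along a sequence $t_j\to\infty$. The flows based at $(p_{t_j},t_j)$ subconverge to an eternal flow $(M',g'(t))$ with nonnegative sectional curvature, on which $\Ric$ or $G$ has a null vector somewhere. The functions $v$ converge to a convex function $v'$, which is proper and bounded below by \eqref{eq proper}, and which satisfies $\n^2v'\leq A\Ric$.

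The manifold $M'$ is simply connected. Indeed, a loop in $M'$ corresponds for large $j$ to a loop in a sublevel set of $v(\cdot,t_j)$, and this set is contractible and has uniformly bounded diameter. If $\Ric$ had a null vector, then by Hamilton's strong maximum principle \cite{Ha86} its kernel would be a nontrivial parallel distribution at some earlier time. Then $M'$ would split off a line on which $v'$ is affine, which contradicts the properness and the lower bound of $v'$. So $\Ric>0$ on the limit, and $G>0$ by Lemma \ref{lem G}. This contradiction proves \eqref{eq tip}.

\medskip
{\it Step 4.} We show that
\begin{equation*}
h:=\Ric-\n^2u\qquad\text{and}\qquad q:=\Delta u+|\n u|^2-\Lambda
\end{equation*}
decay exponentially in space and time.

Both have compact support at $t=0$. We have $\p_th=\Delta_Lh$ and $(\p_t-\Delta)q=2\langle h,\n^2u\rangle$, and the Bianchi identity gives
\begin{equation}\label{eq grad q}
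\n q=\n\tr h-2\dv h-2h(\n u).
\end{equation}
Let $P$ be the bounded solution of $\p_tP=\Delta_LP$ whose initial value is a smooth, compactly supported tensor with $P\geq\pm h$. By Lemma \ref{lem Lich}, $P\geq\pm h$ for all $t$. The function $\theta=\tr P\geq 0$ satisfies
\begin{equation*}
(\p_t-\Delta)\theta=2\langle\Ric,P\rangle=R\theta-\langle G,P\rangle .
\end{equation*}
On compact time intervals, $\theta$ and $q$ decay faster than any exponential in space. Since $\p_tdV=-R\,dV$, for weights $\zeta$ of exponential growth we have
\begin{equation}\label{eq mass}
\frac{d}{dt}\int_M\theta\zeta\,dV=\int_M\theta\,(\p_t+\Delta)\zeta\,dV-\int_M\langle G,P\rangle\zeta\,dV .
\end{equation}

First take $\zeta=1$. By \eqref{eq tip}, $\int_0^\infty\int_{B_t(p_t,D)}|h|\,dV\,dt<\infty$ for every $D$. By \eqref{eq proper} and the bound on $\p_tv$, the distance from $p_t$ to $p_s$ is bounded for $|t-s|\leq 1$. Interior estimates for the linear equation of $h$ then give $\int_0^\infty|\n h|(p_t,t)\,dt<\infty$. Differentiating the equation $\n u(p_t,t)=0$ yields $\n^2u(\dot p_t)=-\n q$. So $|\dot p_t|\leq C|\n h|(p_t,t)$ by \eqref{eq two sided}, \eqref{eq tip} and \eqref{eq grad q}. As distances do not increase along the flow, the fixed point $o=p_0$ satisfies
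\begin{equation*}
d_t(o,p_t)\leq\int_0^t|\dot p_s|\,ds\leq C .
\end{equation*}
Thus \eqref{eq proper} and \eqref{eq tip} hold with $o$ in place of $p_t$.

Next take $\zeta=e^{\delta\rho}$, where $\rho=(1+d_t(o,\cdot)^2)^{1/2}$. Laplacian comparison gives $\Delta\rho\leq n/\rho$ in the sense of distributions. We have $\p_t\rho\leq 0$ everywhere. Since $\Ric\geq\k_1g$ on $B_t(o,1)$, we also have $\p_t\rho\leq-\k_1/2$ outside this ball. Hence there is $D$ such that, for all small $\delta$,
\begin{equation*}
(\p_t+\Delta)\zeta\leq
\begin{cases}
-\tfrac14\k_1\delta\,\zeta&\text{outside }B_t(o,D),\\
(n+1)\delta\,\zeta&\text{in }B_t(o,D).
\end{cases}
\end{equation*}
In $B_t(o,D)$ we have $\langle G,P\rangle\geq\k_D\theta$. So for $\delta$ small compared with $\k_D$, \eqref{eq mass} gives
\begin{equation*}
\frac{d}{dt}\int_M\theta\zeta\,dV\leq-\frac{\k_1\delta}{4}\int_M\theta\zeta\,dV .
\end{equation*}
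The function $v$ is comparable to $\rho$ up to additive constants. By interior estimates, after decreasing $\delta$,
\begin{equation*}
|\n^kh|\leq C_ke^{-\delta(v+t)}\qquad\text{for all }k\geq 0 .
\end{equation*}

By \eqref{eq grad q}, the derivatives of $q$ satisfy the same bounds. By convexity and \eqref{eq proper}, $|\n v|\geq a/2$ outside a ball of fixed radius about $o$. Since $q$ vanishes at spatial infinity, we can integrate $\n q$ outward along the gradient lines of $v$. We conclude that
\begin{equation}\label{eq decay}
|\n^kh|+|\n^kq|\leq C_ke^{-\delta(v+t)}\qquad\text{for all }k\geq 0 .
\end{equation}

\medskip
{\it Step 5.} We identify the limit.

Let $\phi_t$ be the diffeomorphisms generated by $\n u$, with $\phi_0=\mathrm{id}$. Set $\hat g=\phi_t^*g(t)$ and $\hat v=v\circ\phi_t$. Then
\begin{equation*}
\p_t\hat g=-2\phi_t^*h,\qquad \p_t\hat v=q\circ\phi_t .
\end{equation*}
Since $v$ is bounded below, \eqref{eq decay} shows that $|\hat v-f_0|\leq C$ and that the metrics $\hat g(t)$ are uniformly equivalent to $g_0$. We may therefore replace $v$ by $f_0$ in the pullback of \eqref{eq decay}. It follows that $(\hat g,\hat v)$ converges exponentially fast in every $C^k$ to a pair $(g_\infty,f_\infty)$ with $\Ric_{g_\infty}=\n^2f_\infty$ and
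\begin{equation*}
|g_\infty-g_0|+|f_\infty-f_0|+|d(f_\infty-f_0)|\leq Ce^{-\delta f_0}.
\end{equation*}
The limit has nonnegative sectional curvature. Its Ricci curvature is positive by \eqref{eq proper} and \eqref{eq tip}, and $f_\infty$ attains a minimum. So it is an admissible soliton.

Since $(g_0,f_0)=(\bar g,\bar f)$ outside a compact set, Theorem \ref{thm unique} applies with $\Psi=\mathrm{id}$. It gives a diffeomorphism $\iota$ with $\iota^*g_\infty=\bar g$. The theorem follows with $\psi_t=\phi_t\circ\iota$.
\end{proof}

\section{Stability under Small Perturbations}

In this section, norms and derivatives are taken with respect to $\bar g$. The Ricci-DeTurck flow in the frame of the soliton is
\begin{equation}\label{eq DeTurck}
\p_tg=-2\Ric_g+\LL_{W+\n f}\,g,\qquad W^k=g^{ij}\big(\Gamma^k_{ij}-\bar\Gamma^k_{ij}\big).
\end{equation}
Its solutions are Ricci flows modulo diffeomorphisms.

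\begin{proof}[Proof of Theorem \ref{thm local}]
We may assume that $\delta\leq\delta_0$. Let $c$ and $S$ be as in \eqref{eq def S}, and let $h=g-\bar g$. We use the standard theory of the Ricci-DeTurck flow near a background of bounded geometry \cite{Si}; the drift only adds the linear term $\LL_{\n f}h$. The solution exists as long as $|h|$ is small, and it satisfies
\begin{equation}\label{eq Simon}
\big(\p_t-g^{ij}\n_i\n_j-\n_{\n f}\big)|h|^2\leq C|h|^2 .
\end{equation}
For $t\geq 1$, each derivative of $h$ at $(x,t)$ is bounded by a constant times the supremum of $|h|$ on $B(x,1)\times[t-1,t]$. Moreover,
\begin{equation*}
|(\p_t-L)h|\leq C\left(|h|+|\n h|+|\n^2h|\right)^2 .
\end{equation*}

By \eqref{eq Simon}, the quantity $\sup|h|/c$ is finite and grows at most exponentially in time. In particular, $|h|\leq C_1\ve c$ for $t\leq 1$. Suppose that $|h|\leq K\ve c$ on $[0,T]$, where $T>1$. Then $|(\p_t-L)h|\leq CK^2\ve^2c$ on $[1,T]$. By Lemma \ref{lem linear},
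\begin{equation*}
\tfrac{\sigma\delta}{2}\,c\,\bar g\leq S\leq Cc\,\bar g,\qquad(\p_t-L)S\geq\k\delta^2c\,\bar g .
\end{equation*}
Let $C_2=2C_1/(\sigma\delta)$. If $K^2\ve$ is small, the tensors $C_2\ve S\pm h$ are supersolutions on $[1,T]$, and they are nonnegative at $t=1$. Lemma \ref{lem Lich} gives $|h|\leq C_3\ve c$ on $[0,T]$, where $C_3\geq C_1$ does not depend on $K$ or $T$.

Take $K=2C_3$, and then take $\ve$ small. By continuity, the solution exists for all time and satisfies $|h|\leq C_3\ve e^{-\delta(r+\sigma t)}$. The derivatives of $h$ decay at the same rate.
\end{proof}

\end{document}
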